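\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title{Zero, one or infinitely many vortices in a rotating condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the vortices of a two-dimensional rotating Bose--Einstein condensate in the region where its density is small. For a generic radial trap with harmonic tail, we prove that at every repulsive coupling and every rotation between zero and the trap frequency, a stationary state of the Gross--Pitaevskii equation either is an eigenfunction of the angular momentum or has infinitely many vortices. For the exactly harmonic trap, we prove that ground states with a fixed number $n\ge2$ of vortices in the bulk have further vortices outside it, whose total degree diverges in the Thomas--Fermi limit. Both results rely on a holomorphic function which describes the wave function at infinity.
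\end{abstract}

\section{Introduction}

A trapped condensate responds to rotation by nucleating quantized vortices. Those which lie in the bulk of the cloud can be observed, and they can be located mathematically by expanding the energy \cite{IM1,IM2,CR,V}. Outside the bulk the wave function is exponentially small, and its zeros have almost no effect on the energy. Pitaevskii asked whether there are vortices in this region.

The answer is known at the two ends of the range of rotations. Aftalion, Jerrard and Royo-Letelier \cite{AJR} proved that in a radial trap, in the Thomas--Fermi regime and below the first critical velocity, the ground state has no zero in the whole plane; see \cite{GLY} for attractive interactions. Close to the trap frequency one often restricts the energy to the lowest Landau level, where wave functions are Gaussians times entire functions. For that reduced model, Aftalion, Blanc and Nier \cite{ABN} proved that minimizers with a large bulk have infinitely many zeros. Rougerie \cite{R} treated annular condensates, and G\'erard, Germain and Thomann \cite{GGT} classified the stationary waves with finitely many zeros. These proofs use the explicit projection onto the lowest Landau level. We know of no corresponding result for the Gross--Pitaevskii equation itself in a radial trap.

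In this paper we show that invisible vortices do not require fast rotation. In a generic trap they appear exactly when the rotational symmetry is broken, and there are then infinitely many of them.

We work in the units of the trap, with the energy
\begin{equation}\label{E}
E(u)=\int_{\R^2}\Big\{\frac12|\nabla u|^2+\frac12V|u|^2+\frac g4|u|^4-\om\,x^\perp\cdot(iu,\nabla u)\Big\}dx ,
\end{equation}
where $(iu,\nabla u)=\operatorname{Im}(\bar u\nabla u)$, $g>0$ is the coupling constant and $0<\om<1$ is the angular velocity. A ground state minimizes $E$ under the constraint $\int|u|^2=1$. After multiplication by $\sqrt g$, every constrained critical point solves
\begin{equation}\label{GP}
-\Delta u+Vu-2\om Lu+|u|^2u=\mu u,\qquad L=-i\partial_\theta,
\end{equation}
for some $\mu\in\R$.

\subsection{Assumptions}

We assume that
\[
V(x)=|x|^2+W(|x|),\qquad W\in X^k,\qquad k\in\{0,1,\dots,\infty\}.
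\]
Here $X^k$ is the space of real radial functions $W\in C^k(\R^2)$ such that $e^{|x|^2}\partial^\alpha W\to0$ at infinity for $|\alpha|\le k$. With the corresponding weighted supremum norms, it is a separable Banach space for finite $k$ and a Fr\'echet space for $k=\infty$. We do not assume that $W$ is small or that the bulk is a disk.

A \emph{stationary state} is a nonzero solution of \eqref{GP} with $u\in H^1(\R^2)$ and $|x|u\in L^2(\R^2)$. It is \emph{symmetric} if $Lu=du$ for some $d\in\Z$. It has \emph{infinitely many vortices} if there are radii $r_j\to\infty$ such that $u$ does not vanish on $\{|x|=r_j\}$ and its winding numbers on these circles tend to $+\infty$. In that case $u$ has zeros outside every compact set.

\subsection{Main results}

Our main result is the following alternative.

\begin{thm}\label{T1}
For each $k\in\{0,1,\dots,\infty\}$ there is a dense $G_\delta$ set $\mathcal G\subset X^k$ with the following property. If $W\in\mathcal G$, then for all $\om\in(0,1)$ and all $\mu\in\R$, every stationary state either is symmetric or has infinitely many vortices. In particular, the number of its zeros is $0$, $1$ or $\infty$.
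\end{thm}

The set $\mathcal G$ does not depend on $\om$, $\mu$ or $g$. Seiringer \cite[Proposition 1 and Theorem 4]{S} proved that a symmetric ground state can vanish only at the origin, and that for each $\om\in(0,1)$ no ground state is symmetric when $g$ is large. We thus obtain an answer to Pitaevskii's question.

\begin{cor}
Let $W\in\mathcal G$ and $\om\in(0,1)$. A ground state which vanishes at some point other than the origin has infinitely many vortices. If $g$ is large enough, every ground state has infinitely many vortices.
\end{cor}

The next theorem holds for every trap in our class. It shows that the holomorphic structure of the lowest Landau level is present at infinity for all rotations, in the variable $w=r^\om e^{i\theta}$. We set
\[
\rho=\frac2{1+\om}\in(1,2),\qquad \psi_*(r)=e^{-r^2/2}r^{\mu/2-1}.
\]

\begin{thm}\label{T2}
Let $W\in X^0$, and let $u=\sum_m u_m(r)e^{im\theta}$ be a stationary state. The limits $c_m=\lim_{r\to\infty}u_m(r)/(\psi_*(r)r^{\om m})$ exist, and $F(w)=\sum_{m\in\Z}c_mw^m$ is holomorphic in $\C\setminus\{0\}$. Moreover:
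\begin{enumerate}
\item[(i)] $F\not\equiv0$, and $F$ is a monomial if and only if $u$ is symmetric;
\item[(ii)] $\log|F(w)|\le C|w|^\rho$ for $|w|\ge1$;
\item[(iii)] for every large $T$ there is a radius $r$ with $T\le r^\om\le2T$ such that $F\ne0$ on $\{|w|=r^\om\}$ and, uniformly in $\theta$,
\[
u(r,\theta)=\psi_*(r)F(r^\om e^{i\theta})(1+o(1))\qquad\text{as }T\to\infty .
\]
\end{enumerate}
The winding numbers of $u$ on these circles are $O(r^{2\om/(1+\om)})$, and they converge to a limit $d_\infty(u)\in\Z\cup\{+\infty\}$. If $d=d_\infty(u)$ is finite, then the zero set of $u$ is bounded and $F(w)=e^{cw}\sum_{j\le d}b_jw^j$ for some $c,b_j\in\C$.
\end{thm}

Theorem \ref{T1} does not say whether a given trap belongs to $\mathcal G$, so we treat $V=|x|^2$ separately. We use the Thomas--Fermi scaling of \cite{AJR},
\begin{equation}\label{Eep}
E_\ep(u)=\int_{\R^2}\Big\{\frac12|\nabla u|^2+\frac{|u|^4}{4\ep^2}+\frac{|x|^2|u|^2}{2\ep^2}-\Omega\,x^\perp\cdot(iu,\nabla u)\Big\}dx,\qquad\int_{\R^2}|u|^2=1,
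\end{equation}
which becomes \eqref{E}, with $g=\ep^{-2}$ and $\om=\ep\Omega$, after a dilation. The bulk is the disk of radius $R=(2/\pi)^{1/4}$. Ignat and Millot \cite{IM2} showed that its $n$-th vortex appears near
\[
\Omega_n=\frac2{R^2}\big(|\log\ep|+(n-1)\log|\log\ep|\big).
\]

\begin{thm}\label{T3}
Fix $n\ge2$ and $s_0>0$. Let $u_\ep$ minimize \eqref{Eep}, with
\[
\Omega_n+s_0\log|\log\ep|\le\Omega\le\Omega_{n+1}-s_0\log|\log\ep| .
\]
For small $\ep$, the function $u_\ep$ has no zero in the annulus $3R\le|x|\le\exp(\ep^{-1/3})$, and its winding number there is $n$. However,
\[
d_\infty(u_\ep)\to+\infty\qquad\text{as }\ep\to0 .
\]
In particular $u_\ep$ has vortices beyond this annulus.
\end{thm}

Thus the conclusion of \cite{AJR}, that the small density region contains no vortex, already fails for two vortices in the bulk. We do not prove that $d_\infty(u_\ep)=+\infty$ for each fixed $\ep$. Nor do we prove that the exponent $2\om/(1+\om)$ in Theorem \ref{T2} is attained.

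\subsection{Main ideas of the proof}

Let $\Psi_m$ be the decaying solution of the linear equation with angular momentum $m$. The starting point is that $\Psi_{m_1}\Psi_{m_2}\Psi_{m_3}$ is a strict subsolution for the angular momentum $m_1+m_2-m_3$. This allows us to solve \eqref{GP} outside a large disk while keeping the exact decay rate of every mode, and leads to Theorem \ref{T2}.

Since $\rho<2$, a state with finitely many vortices satisfies infinitely many linear relations between its coefficients $c_m$. We prove that radial perturbations of the trap violate them. The framework is that of transversality theory \cite{U,H}. The difficulty is that a radial perturbation only detects the angular average of the density. We overcome it by working at traps which are $C^k$ but nowhere $C^{k+1}$. At such a trap, the vanishing of one average can be differentiated and split repeatedly, and this produces infinitely many identities. The idea is a deterministic version of the use of Norris's lemma \cite{N} in H\"ormander's theorem. We then reach smooth traps by an argument due to Taubes, see \cite[Chapter 3]{MS}.

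For Theorem \ref{T3}, we show that on a suitable circle $F$ reproduces the phase of $u_\ep$ at the edge of the bulk. The Fourier coefficients of this phase can then be computed both from the visible vortices and from the zeros of $F$. The two expressions differ by a factor of order $\sqrt k$ at frequency $k$, which a bounded number of zeros cannot produce.

\section{Properties of auxiliary functions}

Let $H=-\Delta+r^2-2\om L-\mu$. Since $L$ commutes with $-\Delta+r^2$ and $2|L|\le-\Delta+r^2$, the operator $H$ is self-adjoint on
\[
\Sigma=\{u\in H^2(\R^2):|x|^2u\in L^2\}\subset L^\infty
\]
and has compact resolvent. Equation \eqref{GP} reads
\[
Hu=f,\qquad f=-(W+|u|^2)u,
\]
so stationary states belong to $\Sigma$. On the $m$-th mode, $H$ acts as
\[
H_m=-\partial_r^2-\frac1r\partial_r+\frac{n_m^2}{r^2}+q,\qquad n_m=m-\om r^2,\quad q=(1-\om^2)r^2-\mu .
\]
We write $\gamma_m=\mu/2-1+\om m$, and we denote by $r_0\ge2$ a radius with $q(r_0)\ge2$.

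\begin{lem}\label{L.psi}
For $m\in\C$ there is a solution $\psi_m=\psi_*(r)r^{\om m}\,\Xi(m,r)$ of $H_m\psi_m=0$ such that, for large $r$, $\Xi$ is holomorphic in $m$ and
\begin{equation}\label{Xi}
|\Xi(m,r)-1|\le e^{C(1+|m|^2)/r^2}-1\qquad\text{for }|m|\le r^2/4 .
\end{equation}
For $m\in\Z$ we have $\psi_m>0$ on $[r_0,\infty)$, and
\begin{gather}
P_m:=-r\psi_m'/\psi_m\ge\max\{|n_m|,\,r\sqrt q\}\qquad\text{on }[r_0,\infty),\label{P}\\
\psi_m(r_0)\ge C^{-|m|-1}|m|^{(|m|+\om m)/2}.\label{low}
\end{gather}
\end{lem}

\begin{proof}
The equation for $\psi_m$ follows from the Volterra equation
\[
\Xi(r)=1+(m^2-\gamma_m^2)\int_r^\infty\!\!\int_s^\infty e^{s^2-\tau^2}\Big(\frac\tau s\Big)^{2\gamma_m+1}\frac{\Xi(\tau)}{\tau^2}\,d\tau\,ds .
\]
If $r$ is large and $|m|\le r^2/4$, then $|2\gamma_m+1|\le r^2$, so that $|e^{s^2-\tau^2}(\tau/s)^{2\gamma_m+1}|\le e^{-(\tau^2-s^2)/2}$. The $j$-th term of the iteration is therefore bounded by $(|m^2-\gamma_m^2|/2r^2)^j/j!$, which proves \eqref{Xi}. We also find $P_m=r^2-\gamma_m+o(1)$ as $r\to\infty$.

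Let $m\in\Z$. Positivity follows from $q>0$ and the maximum principle. We have
\[
rP_m'=P_m^2-n_m^2-r^2q .
\]
The functions $y=P_m\pm n_m$ are positive near infinity, and $ry'\le r^2(2\om-q)<0$ at any zero of $y$. Hence they are positive on $[r_0,\infty)$. If $P_m<r\sqrt q$ at some point, then $P_m$ decreases from there on, because $r^2q$ increases. This is impossible, and \eqref{P} follows.

For large $|m|$ we have $m^2\ge\gamma_m^2$, so $\Xi\ge1$ at $r_m=2|m|^{1/2}$. Thus $\psi_m(r_m)\ge C^{-|m|}|m|^{\om m/2}$. Integrating $P_m\ge|m|-r^2$ between $r_0$ and $r_m$ gives \eqref{low}.
\end{proof}

Set $\Psi_m=\psi_m/\psi_m(r_0)$. Let $G_m$ be the inverse of $H_m$ on $(r_0,\infty)$ with zero data at $r_0$ and at infinity. It preserves positivity.

\begin{lem}\label{L.tri}
If $m=m_1+m_2-m_3$, then
\[
G_m(\Psi_{m_1}\Psi_{m_2}\Psi_{m_3})\le\frac{\Psi_m}{2q(r_0)},\qquad G_m(e^{r_0^2-r^2}\Psi_m)\le\Psi_m .
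\]
\end{lem}

\begin{proof}
Let $\Theta=\Psi_{m_1}\Psi_{m_2}\Psi_{m_3}$. Since $n_m=n_{m_1}+n_{m_2}-n_{m_3}$, \eqref{P} gives
\[
r^2\frac{H_m\Theta}{\Theta}=n_m^2-\sum_an_{m_a}^2-2\sum_{a<b}P_{m_a}P_{m_b}-2r^2q\le-2r^2q .
\]
Hence $H_m(\Psi_m-\Theta)\ge2q(r_0)\Theta$. As $\Psi_m-\Theta$ vanishes at $r_0$ and at infinity, we get $2q(r_0)G_m\Theta\le\Psi_m-\Theta$. For $\Theta=e^{r_0^2-r^2}\Psi_m$ we have $H_m\Theta=-(4r^2-4+4P_m)\Theta\le-\Theta$, and we conclude in the same way.
\end{proof}

We also need the solutions which are regular at the origin.

\begin{lem}\label{L.phi}
Given $(\mu,\om)$, there are an integer $m_0$ and a complex neighborhood of $(\mu,\om)$ with the following property. For $|m|>m_0$ there is a regular solution $\varphi_m$ of $H_m\varphi_m=0$, holomorphic with respect to the parameters in this neighborhood, such that $|\varphi_m|\le r^{|m|}e^{r^2/2}$. For real parameters,
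\[
r(\varphi_m'\psi_m-\varphi_m\psi_m')=1,\qquad 0<r^2\varphi_m\psi_m\le C\ \text{ on }[r_0,\infty),\qquad \lim_{r\to\infty}2r^2\varphi_m\psi_m=1,
\]
where $C$ does not depend on $m$.
\end{lem}

\begin{proof}
Let $a=(|m|+1-\om m-\mu/2)/2$. Choose $m_0$ and the neighborhood so that $\re a\ge1$ and $|a|\le|m|+1$. With Kummer's function $M$, put
\[
\varphi_m=\frac{\Gamma(a)}{2\,|m|!}\,r^{|m|}e^{-r^2/2}M(a,|m|+1,r^2).
\]
The upper bound follows from $|\Gamma(a)|\le|m|!$ and $|M|\le e^{r^2}$. The classical asymptotics of $M$ give $\varphi_m\sim\frac12e^{r^2/2}r^{-\gamma_m-2}$, and hence the limit and the Wronskian. For real parameters the potential in $H_m$ is at least $4a-2>0$, so $\varphi_m'\ge0$. Therefore $\varphi_m\psi_m\le1/P_m\le C/r^2$.
\end{proof}

\section{The far field}

For a function $u$ on $\{r\ge r_0\}$, we set
\[
\|u\|_*=\sum_m\sup_{r\ge r_0}\frac{|u_m|}{\Psi_m},\qquad u^{\rm lin}=\sum_mu_m(r_0)\Psi_me^{im\theta},\qquad b(u)=\sum_m|u_m(r_0)| .
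\]
We call $r_0$ \emph{admissible} for $u$ if $\|W\|_{X^0}e^{-r_0^2}\le1/8$ and $b(u)^2\le q(r_0)/48$. A stationary state has arbitrarily large admissible radii, since $u$ and $Lu$ belong to $L^2$.

\begin{prop}\label{P.ext}
Let $r_0$ be admissible for a solution $u\in\Sigma$ of \eqref{GP}. Then $\|u\|_*\le2b(u)$, and if $W=0$, then $\|u-u^{\rm lin}\|_*\le2b(u)^3$. If $r_0$ is also admissible for a second solution $\tilde u\in\Sigma$, then $z=u-\tilde u$ satisfies
\begin{equation}\label{inj}
\|z-z^{\rm lin}\|_*\le\tfrac13b(z).
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal Tz=-\sum_mG_m[((W+|z|^2)z)_m]e^{im\theta}$. By Lemma \ref{L.tri}, the cubic part of $\mathcal T$ is trilinear of norm at most $1/(2q(r_0))$ for $\|\cdot\|_*$, and its linear part has norm at most $1/8$. So $\mathcal T$ is $\frac14$-Lipschitz on the ball $\|z\|_*^2\le q(r_0)/12$, and $z\mapsto u^{\rm lin}+\mathcal Tz$ has a fixed point $\hat u$ with $\|\hat u\|_*\le2b(u)$. All the assertions follow once we know that $\hat u=u$.

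By \eqref{P}, $\hat u$ has Gaussian decay. It is thus the finite energy solution of a linear Dirichlet problem with right-hand side in $L^2$ and with the boundary values of $u$. Test the difference of the two equations with $y=u-\hat u$. The cubic term is monotone, so
\[
\int_{r>r_0}|\nabla y-i\om x^\perp y|^2+(q+W)|y|^2\le0 .
\]
Since $q+W>0$, we obtain $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix an admissible $r_0$ and an exponent $\sigma\in(\om\rho,1)$. We write $K=r^\sigma$.

\emph{Step 1. Decay of the modes.} By Proposition \ref{P.ext} and \eqref{low},
\begin{equation}\label{Am}
|u_m|\le A_m\psi_m\ \text{ on }[r_0,\infty),\qquad A_m=C^{|m|+1}|m|^{-(|m|+\om m)/2}.
\end{equation}
For every fixed $B\ge1$, for $t\ge1$ and for large $r$, it follows that
\begin{equation}\label{sums}
\sum_mB^{|m|}A_mt^m\le e^{C_Bt^\rho},\qquad\sum_{|m|>K}B^{|m|}A_mr^{\om m}\le e^{-K}.
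\end{equation}
If $|m|\le r^2/4$, then \eqref{Xi} gives $|u_m|\le C^{|m|+1}A_m\psi_*r^{\om m}$. If $|m|>r^2/4$ and $r$ is large, then \eqref{P} gives
\[
|u_m|\le C(r_0/r)^{|m|}e^{r^2/2}\le e^{-r^2-|m|}.
\]
Since $\om\rho<1$, we conclude that for all $j\ge0$ and $r\ge r_0$,
\begin{equation}\label{decay}
\sum_m|m|^j|u_m|\le C_je^{-2r^2/5},\qquad |f|\le Ce^{-6r^2/5}.
\end{equation}

\emph{Step 2. The function $F$.} As $u_m/\psi_m$ is bounded, the equation $H_mu_m=f_m$ integrates to
\[
\Big(\frac{u_m}{\psi_m}\Big)'=\frac1{r\psi_m^2}\int_r^\infty\psi_mf_m\,s\,ds .
\]
Let $r$ be large and $|m|\le K$. Then $\psi_m$ is decreasing, and $\psi_m(r)/\psi_m(s)\le2e^{s^2-r^2}$ for $s\ge r$ by \eqref{Xi}. Hence $c_m$ exists, $|c_m|\le A_m$, and
\begin{equation}\label{cm}
|u_m-c_m\psi_m|\le Ce^{-6r^2/5}\qquad(|m|\le K).
\end{equation}
The constant here depends only on the bound for $f$ in \eqref{decay}. Now \eqref{sums} shows that $F$ is holomorphic in $\C\setminus\{0\}$ and satisfies (ii). With Step 1, we also obtain
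\begin{equation}\label{expand}
u=\psi_*(r)\Big[\sum_{|m|\le K}c_m\Xi(m,r)w^m+O(e^{-K})\Big],\qquad w=r^\om e^{i\theta}.
\end{equation}
For later use, we note that Lemma \ref{L.phi} and an integration by parts give
\begin{equation}\label{green}
c_m=\int_0^\infty\varphi_mf_m\,r\,dr\qquad(|m|>m_0).
\end{equation}

Suppose that two solutions with a common admissible radius have the same $F$. Letting $r\to\infty$ in \eqref{inj}, we find $b(z)\le b(z)/3$. So they agree for $r\ge r_0$, and everywhere by unique continuation. Comparing $u$ with $0$ shows that $F\not\equiv0$. If $F=c_dw^d$, comparing $u$ with $e^{-id\alpha}u(r,\theta+\alpha)$ shows that $u$ is symmetric. The converse is clear, and (i) is proved.

\emph{Step 3. Choice of the circles.} Let $w_j$ be the zeros of $F$ in $\{|w|\ge1\}$. Dividing by a Weierstrass product and splitting the Laurent series of the logarithm, we write $F=w^{d_0}e^{h(1/w)}F_1(w)$, where $h$ is holomorphic near the closed unit disk and $F_1$ is entire with zeros $w_j$. By (ii), $\log|F_1|\le C(1+|w|^\rho)$. Jensen's formula and Hadamard's theorem then give $\#\{|w_j|\le t\}\le Ct^\rho$ and
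\begin{equation}\label{had}
F(w)=w^{d_0}e^{h(1/w)+c'w+c''}\prod_j\Big(1-\frac w{w_j}\Big)e^{w/w_j}.
\end{equation}
Let $J$ be the number of zeros with $|w_j|\le20T$. Remove from $[T,2T]$ an interval of length $T/(4J)$ centered at each of their moduli, and average over the remaining set. We find $t\in[T,2T]$ such that
\[
\sum_{|w_j|\le20T}\frac T{|t-|w_j||}\le CT^\rho\log T .
\]
Since $1<\rho<2$, we also have
\[
\sum_{|w_j|\le20T}\frac T{|w_j|}+\sum_{|w_j|>20T}\frac{T^2}{|w_j|^2}\le CT^\rho .
\]
Estimating the factors in \eqref{had} one at a time, we get
\begin{equation}\label{good}
|F(we^s)|\le|F(w)|e^{K'|s|}\qquad\text{for }|w|=t,\ s\in\C,\ |s|\le1,
\end{equation}
where $K'=CT^\rho\log T$. We use this repeatedly with imaginary $s$, together with $\max_{|w|=t}|F|\ge t^{-C}$, to find $|F|\ge e^{-4K'}$ on $\{|w|=t\}$.

\emph{Step 4. Conclusion.} Let $r^\om=t$, so that $K'=o(K)$. Fix $w$ with $|w|=t$, and put $F_K(s)=\sum_{|m|\le K}c_mw^me^{ms}$. We claim that
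\[
|F_K(s)|\le2|F(w)|e^{2K|s|}\qquad\text{for all }s\in\C .
\]
For $|s|\le1$ this follows from \eqref{good} and the second bound in \eqref{sums}. For $|s|\ge1$ it follows from the first bound in \eqref{sums}. Cauchy's inequality on $|s|=j/K$ now gives $|F_K^{(j)}(0)|\le2(e^2K)^j|F(w)|$.

By \eqref{Xi} on $|m|\le r$, we can write $\Xi(m,r)=\sum_j\xi_jm^j$, with $\xi_0=1+O(r^{-2})$ and $|\xi_j|\le Cr^{-j}$. The sum in \eqref{expand} is therefore
\[
\sum_j\xi_jF_K^{(j)}(0)=F(w)\big(1+O(K/r)\big).
\]
The error $O(e^{-K})$ is also $o(|F(w)|)$, and (iii) is proved.

The winding number of $u$ on this circle is $d_0+\#\{|w_j|<t\}$. It is nondecreasing in $t$, and it is $O(r^{\om\rho})$. If there are finitely many $w_j$, then every large $t$ satisfies \eqref{good}, so $u$ has no large zeros. The stated form of $F$ follows from \eqref{had}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Until the last step of the proof, $k$ is finite. We say that $W\in X^k$ is \emph{rough} if it is of class $C^{k+1}$ on no interval of radii. Rough functions form a residual set. Indeed, the set of $W$ whose $k$-th radial derivative has a given Lipschitz bound on a given rational interval is closed and nowhere dense.

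We use the real scalar product $\langle y,z\rangle=\re\int\bar yz$. The linearization of \eqref{GP} at $u$ is
\[
\cL=H+\cV,\qquad\cV y=(W+2|u|^2)y+u^2\bar y .
\]
It is self-adjoint on $\Sigma$ and has compact resolvent. For a continuous solution $\Phi$ of $\cL\Phi=0$, possibly growing at infinity, we put
\[
J_\Phi(r)=\re\int_0^{2\pi}\bar\Phi u\,d\theta .
\]

\begin{lem}\label{L.rough}
Assume that $W$ is rough and that $J_\Phi\equiv0$. Then for all $r>0$ and all integers $j,n\ge0$,
\begin{equation}\label{hidden}
\re\int_0^{2\pi}\bar\Phi\,L^ju\,d\theta=0,\qquad\re\int_0^{2\pi}\bar\Phi\,|u|^{2n}u\,d\theta=0 .
\end{equation}
\end{lem}

\begin{proof}
With $t=\log r$ and $p=\partial_tu$, equation \eqref{GP} becomes
\[
\partial_tp=L^2u-2\om e^{2t}Lu+e^{2t}|u|^2u+h(t)u,\qquad h(t)=e^{2t}(V(e^t)-\mu).
\]
Since $W$ is radial, difference quotients in $\theta$ and elliptic regularity show that $u$ and $\Phi$ are $C^{k+2}$ functions of $t$ with values in $C^\infty(S^1)$.

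Consider the finite sums $Q=\sum_je^{2jt}\int Q_j\,d\theta$, where each $Q_j$ is a real-valued polynomial in $u,\bar u,p,\bar p$ and their $\theta$-derivatives. Let $\delta Q(t)$ be the differential of $Q$ at $(u,p)(t)$ in the direction $(\Phi,\partial_t\Phi)(t)$. It is a $C^{k+1}$ function of $t$. Let $\mathcal A$ be the space of those $Q$ for which $\delta Q\equiv0$. By assumption, $\int|u|^2d\theta\in\mathcal A$.

Write $B\partial_u$ and $B\partial_p$ for the derivatives in the direction $B$ with respect to $u$ and $p$. Set
\[
Y=u\,\partial_p,\qquad D=p\,\partial_u+\partial_t+(L^2u-2\om e^{2t}Lu)\,\partial_p+e^{2t}|u|^2u\,\partial_p .
\]
Since $\Phi$ solves the linearized equation,
\[
\frac d{dt}\delta Q=\delta(DQ)+h\,\delta(YQ).
\]
Let $Q\in\mathcal A$. On any interval where $\delta(YQ)\ne0$, this identity shows that $h$ is $C^{k+1}$, which is excluded. Hence $YQ\in\mathcal A$, and then $DQ\in\mathcal A$.

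It follows that $\mathcal A$ is invariant under $[Y,D]=u\partial_u-p\partial_p$. So $\mathcal A$ is graded by the weight $\deg_u-\deg_p$. The four terms of $D$ change this weight by $-2$, $0$, $2$ and $4$, and therefore each of them preserves $\mathcal A$. The invariance under $\partial_t$ further allows us to separate the powers of $e^{2t}$. Since $\om\ne0$, we find that $\mathcal A$ is invariant under $p\,\partial_u$, under $(Lu)\partial_p$ and under $|u|^2u\,\partial_p$.

If $Q\in\mathcal A$ depends only on $u$, we deduce by composition that $dQ[Lu]$ and $dQ[|u|^2u]$ belong to $\mathcal A$. Starting from $\int|u|^2$, we obtain $\int\bar uL^ju\in\mathcal A$ and $\int|u|^{2n+2}\in\mathcal A$. This is \eqref{hidden}.
\end{proof}

For an integer $N\ge2$, let $\cS_N$ be the set of all $(W,\mu,\om,c,u)\in X^k\times\R^2\times\C\times\Sigma$ such that $u$ solves \eqref{GP} and the following conditions hold:
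\begin{itemize}
\item $|\mu|\le N$, $|c|\le N$, $\frac1N\le\om\le1-\frac1N$, $|u|\le Ne^{-2r^2/5}$, and $|c_m|\le N$ for all $m$;
\item $|c_m|\ge1/N$ for at least two indices $m\in[-N,N]$;
\item the coefficients of $e^{-cw}F$ vanish above the index $N$, that is,
\begin{equation}\label{rel}
\sum_{m\le l}\frac{(-c)^{l-m}}{(l-m)!}\,c_m=0\qquad\text{for all }l>N .
\end{equation}
\end{itemize}
By Theorem \ref{T2} and \eqref{decay}, every nonsymmetric stationary state with $d_\infty<\infty$ occurs in some $\cS_N$. Let $\mathcal B_N\subset X^k$ be the projection of $\cS_N$. We must show that $\mathcal B_N$ is nowhere dense.

Consider a sequence in $\cS_N$ along which $W$ converges. The functions $u$ are bounded in $\Sigma$, and the equation shows that a subsequence converges in $\Sigma$. Each $c_m$ converges along it, because \eqref{cm} is uniform on the sequence. All the conditions pass to the limit. Thus the $c_m$ are continuous on $\cS_N$, the projection $\cS_N\to X^k$ is proper, and $\mathcal B_N$ is closed.

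Fix a point of $\cS_N$, and let $m_0$ be given by Lemma \ref{L.phi}. To a finitely supported complex sequence $\beta=(\beta_l)_{l>\max(N,m_0)}$ we associate
\[
\tau_m=\sum_{l\ge m}\beta_l\frac{(-c)^{l-m}}{(l-m)!},\qquad\Phi^0=\sum_{|m|>m_0}\bar\tau_m\varphi_me^{im\theta}.
\]
By Lemma \ref{L.phi}, $H\Phi^0=0$ and $|\Phi^0|\le Ce^{3r^2/5}$. Cauchy's inequality shows that $e^{-3r^2/5}\Phi^0\in L^\infty$ is a locally Lipschitz function of $(\mu,\om,c)$. By \eqref{green} and \eqref{rel}, at all nearby points of $\cS_N$ we have
\begin{equation}\label{dual}
\langle\Phi^0,f\rangle=-2\pi\re\sum_{|m|\le m_0}\tau_mc_m ,
\end{equation}
where each quantity is computed with the parameters of that point.

Note that $\cV\Phi^0\in L^2$. For $\beta$ in a real subspace of finite codimension, it is orthogonal to $\ker\cL$. There is then a unique $\chi\in\Sigma$ orthogonal to $\ker\cL$ with $\cL\chi=-\cV\Phi^0$, and $\Phi=\Phi^0+\chi$ solves $\cL\Phi=0$.

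\begin{lem}\label{L.rank}
If $W$ is rough, the functions $J_\Phi$ obtained in this way span a space of infinite dimension.
\end{lem}

\begin{proof}
It suffices to find an infinite-dimensional real space of sequences $\beta$ in which $J_\Phi\equiv0$ implies $\beta=0$. There are two cases.

\emph{Case 1: $c_l\ne0$ for infinitely many $l>0$.} We take $\beta_l=t_l\bar c_l$ with $t_l\in\R$. Suppose that $J_\Phi\equiv0$. Multiply the first identity in \eqref{hidden} by $2r^2$ and let $r\to\infty$. The contribution of $\chi$ tends to zero by \eqref{decay}, since $\chi$ is bounded. By Lemma \ref{L.phi} and \eqref{Am}, $2r^2\varphi_mu_m$ tends to $c_m$ and is bounded by $CA_m$. Dominated convergence gives
\[
\sum_{|m|>m_0}m^j\re(\tau_mc_m)=0\qquad\text{for all }j\ge0 .
\]
So the entire function $\sum_m\re(\tau_mc_m)e^{ms}$ vanishes identically, and $\re(\tau_mc_m)=0$ for $|m|>m_0$. If $l$ is the largest index with $\beta_l\ne0$, then $\tau_l=\beta_l$ and $t_l|c_l|^2=0$. This is a contradiction.

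\emph{Case 2: $F=c_dw^d(1+\kappa w^{-s}+\cdots)$, with $c_d\kappa\ne0$ and $s\ge1$,} where the dots denote lower powers. Then \eqref{rel} forces $c=0$, so that $\tau=\beta$. We take $\beta$ supported on the indices $l=d+js$ with $j$ large, and of the form $\beta_l=t_l\bar c_d\kappa^j$ with $t_l\in\R$.

By \eqref{expand}, for every fixed $j_0<d$,
\[
u=\psi_*\Big[\sum_{j_0\le m\le d}c_m\Xi(m,r)w^m+O(r^{\om j_0})\Big].
\]
We insert this in $|u|^{2n}u=u^{n+1}\bar u^n$, with $j_0$ very negative. Consider a term of frequency $l$ in which the indices of the $n+1$ factors $u$ have sum $S$. It carries the power $r^{\om(2S-l)}$. This is largest when all these indices equal $d$. Writing $[F^n]_m$ for the coefficient of $w^m$ in $F^n$, we obtain
\[
\varphi_l\,(|u|^{2n}u)_l=\frac{\psi_*^{2n}}{2r^2}\,r^{2\om((n+1)d-l)}\Big(c_d^{n+1}\,\overline{[F^n]_{(n+1)d-l}}+o(1)\Big).
\]
Suppose that $J_\Phi\equiv0$, and let $l=d+js$ be the smallest index with $\beta_l\ne0$. In the second identity of \eqref{hidden}, the other indices contribute lower powers of $r$, and $\chi$ contributes $O(\psi_*^{2n+1}r^{C})$. Moreover $[F^n]_{nd-js}=c_d^n\pi_j(n)$, where $\pi_j$ is a polynomial of degree $j$ with leading coefficient $\kappa^j/j!$. Hence
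\[
\re\big(\beta_lc_d\,\overline{\pi_j(n)}\big)=0\qquad\text{for all }n\ge1 .
\]
The coefficient of $n^j$ gives $t_l|c_d|^2|\kappa|^{2j}=0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Step 1. A local estimate.} Fix a point of $\cS_N$ with $W$ rough, and let $\Pi$ be the projection onto $\ker\cL$. To each nearby point we attach the finitely many parameters
\[
\xi=\big(\mu,\om,c,(c_m)_{|m|\le m_0},\Pi u\big)\in\R^p .
\]
Take two nearby points, marked by $'$ and $''$. Put $Z=W'-W''$, $y=u'-u''$ and $\delta=|\xi'-\xi''|$. Below, $o(\cdot)$ refers to the limit in which both points tend to the fixed one.

Subtracting the two equations, we get in $L^2$
\begin{equation}\label{diff}
\cL y=-Zu+O(\delta)+o(\|Z\|_{X^k}+\|y\|_\Sigma).
\end{equation}
Since $|\Pi y|\le C\delta$, it follows that $\|y\|_\Sigma\le C(\|Z\|_{X^k}+\delta)$. The three solutions are bounded by $Ne^{-2r^2/5}$, so dominated convergence gives
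\[
\big\|e^{3r^2/5}(f'-f''+Zu+\cV y)\big\|_{L^1}=o(\|Z\|_{X^k}+\|y\|_\Sigma).
\]
Let $\Phi=\Phi^0+\chi$ be one of the solutions constructed at the fixed point. We subtract the two identities \eqref{dual} and use the Lipschitz dependence of $\Phi^0$ on the parameters. This yields
\[
\langle\Phi^0,Zu+\cV y\rangle=O(\delta)+o(\|Z\|_{X^k}).
\]
On the other hand, $\langle\Phi^0,\cV y\rangle=-\langle\chi,\cL y\rangle$. By \eqref{diff}, we conclude that
\begin{equation}\label{key}
\int_0^\infty ZJ_\Phi\,r\,dr=\langle\Phi,Zu\rangle=O(\delta)+o(\|Z\|_{X^k}).
\end{equation}

\emph{Step 2. Finite $k$.} By Lemma \ref{L.rank}, we can choose $p+1$ linearly independent functions $J_\Phi$. They define $p+1$ independent continuous functionals on $X^k$. Let $X'\subset X^k$ be a subspace of dimension $p+1$ on which these functionals are still independent. In a small closed neighborhood of the fixed point, \eqref{key} implies
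\[
\|W'-W''\|_{X^k}\le C|\xi'-\xi''|\qquad\text{whenever }W'-W''\in X'.
\]
Thus the projection of this neighborhood meets each translate of $X'$ in a Lipschitz image of a subset of $\R^p$, which has measure zero. The projection therefore has empty interior, and it is closed by properness.

Since $\cS_N$ is a separable metric space, countably many such neighborhoods cover the points at which $W$ is rough. The other functions $W$ form a meager set. So the closed set $\mathcal B_N$ is meager, and hence nowhere dense. We take $\mathcal G=X^k\setminus\bigcup_N\mathcal B_N$.

\emph{Step 3. Smooth traps.} The definition of $\mathcal B_N$ depends on $k$ only through the ambient space. Hence $\mathcal B_N\cap X^\infty$ is closed in $X^\infty$. Every nonempty open set of $X^\infty$ contains the smooth elements of some ball of $X^k$ with $k$ finite. By Step 2 this ball contains an open set disjoint from $\mathcal B_N$, and $X^\infty$ is dense in $X^k$. So $\mathcal B_N\cap X^\infty$ is nowhere dense, and we conclude as before.

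Finally, the zero set of a symmetric state consists of circles and possibly the origin. If it is finite, it has at most one point.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We now use the variables of \eqref{Eep}. We write $u=u_\ep$, $\Lambda=|\log\ep|$, $a=R^2-r^2$ and $\om=\ep\Omega$. The letter $\alpha$ denotes a small positive constant which may change from line to line. A quantity is \emph{exponentially small} if it is $O(\exp(-\ep^{-\alpha}))$. We fix
\[
\delta_*=\ep^{0.66},\qquad M=\ep^{-0.51}.
\]
Let $\eta$ be the positive minimizer for $\Omega=0$, which is radial and decreasing. Let $\lambda/\ep^2$ and $\lambda_\ep/\ep^2$ be the Lagrange multipliers of $u$ and $\eta$. Put
\begin{gather*}
v=u/\eta,\qquad\ell=\frac{\lambda-\lambda_\ep}{\ep^2},\qquad\xi(r)=\int_r^\infty s\eta^2\,ds,\qquad Jv=\tfrac12\operatorname{curl}(iv,\nabla v),\\
e(v)=\frac{\eta^2}2|\nabla v|^2+\frac{\eta^4}{4\ep^2}(|v|^2-1)^2,\qquad\cE(\delta)=\int_{|x|>R-\delta}e(v).
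\end{gather*}
Then
\begin{equation}\label{veq}
-\eta^{-2}\operatorname{div}(\eta^2\nabla v)-2\Omega Lv+\mathcal N=\ell v,\qquad\mathcal N=\ep^{-2}\eta^2(|v|^2-1)v .
\end{equation}

\subsection{Known estimates}

We use the following published results.

(a) By \cite[Sections 2 and 3]{AJR}, $|\lambda_\ep-R^2|\le C\ep\Lambda^{1/2}$, and $\xi/\eta^2\to a^+/4$ uniformly, with $\xi/\eta^2\le C(a^++\ep^{2/3})$. On functions of unit mass,
\[
E_\ep(\eta z)=E_\ep(\eta)+\cF(z),\qquad\cF(z)=\int e(z)-2\Omega\int\xi Jz .
\]
On such functions $E_\ep(u)$ also differs by a constant from $G^1(u)-\Omega\langle u,Lu\rangle$, where
\[
G^1(u)=\int\frac12|\nabla u|^2+\frac{(|u|^2-a^+)^2}{4\ep^2}+\frac{a^-|u|^2}{2\ep^2},\qquad G^1(\eta)\le C\Lambda .
\]

(b) By \cite[Theorem 1]{GP}, after a rescaling which turns $\lambda_\ep$ into $1$, we have $\eta=\ep^{1/3}\nu(\ep^{-2/3}(1-r^2))+O(\ep^{2/3})$ uniformly. Here $\nu>0$ is the Hastings--McLeod solution, and $\nu(y)=y^{1/2}(1+O(y^{-3}))$ as $y\to+\infty$.

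In particular, $\eta^2\ge c\ep^{2/3}$ for $r\le R+\ep^{2/3}$. For each $\beta<2/3$, we also get $\eta^2=a(1+O(\ep^\alpha))$ for $r\le R-\ep^\beta$. The Riccati argument for \eqref{P} gives $-\eta'/\eta\ge\ep^{-1}(r^2-\lambda_\ep)^{1/2}$ for $r^2>\lambda_\ep$, so $\eta$ is exponentially small for $r\ge R+\ep^\beta$. It follows that $\xi/\eta^2=\frac a4(1+o(1))$ for $r\le R-\delta_*$.

(c) Let $U$ be a bounded open set, $z\in H^1(U)$, $\zeta\in C_c^{0,1}(U)$ and $0<t<1$. Set $e_t(z)=\frac12|\nabla z|^2+\frac1{4t^2}(|z|^2-1)^2$ and $I=\int_Ue_t(z)$. For $1<\kappa<2$, \cite[Lemma 8]{J}, in the form of \cite[Lemma 4.1]{AJR}, gives
\[
\Big|\int\zeta Jz\Big|\le\kappa\int|\zeta|\frac{e_t(z)}{|\log t|}+Ct^{(\kappa-1)/50}(1+\|\zeta\|_{W^{1,\infty}})^2(1+I).
\]
By \cite{JS}, we also have $|\int\zeta Jz|\le CtIe^{I/\pi}\|\nabla\zeta\|_\infty$.

(d) By \cite{IM2}, for every $R'<R$ and small $\ep$, we have $|v|\ge\frac12$ in $B_{R'}$ outside a bounded number of disjoint disks of radius at most $\ep^\alpha$. Exactly $n$ of these disks carry a nonzero degree, which is $+1$. Their centers satisfy $|p_j|\le C\Omega^{-1/2}$ and $|p_i-p_j|\ge c\,\Omega^{-1/2}$ for $i\ne j$.

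\subsection{The edge of the bulk}

\begin{lem}\label{L.edge}
We have $|\ell|\le C\Lambda^2$ and $|v|\le2\eta^{-\ep}$. Moreover, for some fixed $\delta_0>0$,
\begin{equation}\label{mono}
\cE(\delta)\le\delta^{3/2}\,o(\Lambda)\qquad\text{uniformly for }\delta_*\le\delta\le\delta_0 .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1. Global bounds.} Since $\int r^2|u|^2\le R^2+2\ep^2G^1(u)$, the inequality $E_\ep(u)\le E_\ep(\eta)$ gives $G^1(u)\le C\Lambda^2$ and $|\langle u,Lu\rangle|\le C\Lambda$. As $\cF(v)\le0$, we get $\int e(v)\le C\Lambda^2$. Stationarity under mass-preserving dilations yields
\[
\lambda/\ep^2=3E_\ep(u)-\int|\nabla u|^2+\Omega\langle u,Lu\rangle .
\]
The same identity holds for $\eta$, and so $|\ell|\le C\Lambda^2$.

By the magnetic Kato inequality, $|u|$ is a subsolution of
\[
-\Delta U+\ep^{-2}\big((1-\om^2)r^2+U^2-\lambda\big)U=0 .
\]
For $U=2T\eta^{1-\ep}$ with $T\ge1$, the left-hand side is at least
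\[
\big[\ep^{-1}(r^2-\lambda_\ep)+3\ep^{-2}\eta^2-\Omega^2r^2-\ell\big]U,
\]
which is positive by (b). The maximum principle holds in $\{r>2R\}$, so $|u|\le U$ everywhere for large $T$. Decreasing $T$ and using the strong maximum principle, we reach $T=1$. Note that $v$ is then bounded in $B_{2R}$, since $\eta\ge e^{-C/\ep}$ there by Harnack's inequality.

\emph{Step 2. The Jacobian.} Let $\hat v=v/\max(|v|,\frac12)$. The currents of $v$ and $\hat v$ differ by at most $2||v|^2-1||\nabla v|$. In $B_{R'}$, $J\hat v$ is supported in the disks of (d). Hence, for $\zeta\in C_c^{0,1}(B_{R'})$,
\begin{equation}\label{jac}
\int\zeta Jv=\pi\sum_j\zeta(p_j)+O(\ep^\alpha\|\zeta\|_{W^{1,\infty}}).
\end{equation}

Next let $0\le\zeta\le1$ with $|\nabla\zeta|\le C\Lambda^2$, and suppose that $\int e(z)\le C\Lambda^2$. For fixed $\kappa\in(1,2)$ we claim that
\begin{equation}\label{wjac}
2\Omega\Big|\int\zeta\xi Jz\Big|\le\int\zeta\Big(\kappa\frac{a^+}{R^2}+o(1)\Big)e(z)+O(\ep^\alpha).
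\end{equation}
As in \cite{AJR}, we split the integral with a cutoff. Where $r\le R-\Lambda^{-2}$, we apply the first estimate in (c) with $t=C\ep\Lambda$, for which $\eta^2e_t(z)\le e(z)$, and we use $\Omega/\Lambda\to2/R^2$. Where $r\ge R-2\Lambda^{-2}$, (a) gives the pointwise bound $2\Omega\xi|Jz|\le o(1)e(z)$.

We have $\int e(v)\le2\Omega\int\xi Jv$. Using \eqref{jac} in $B_{R/2}$, and \eqref{wjac} outside $B_{R/4}$ with $\kappa$ close to $1$, we find $\int e(v)\le C\Lambda$. Then \eqref{wjac} with $\zeta=1$ and $\kappa\downarrow1$ gives $\int(1-a^+/R^2)e(v)=o(\Lambda)$. Thus $\cE(\delta_0)=o(\Lambda)$ for every fixed $\delta_0<R$.

\emph{Step 3. A differential inequality.} We show that, if $\delta_0$ is small,
\begin{equation}\label{ode}
\cE\le\tfrac23\,\delta\cE'+C\delta^2\qquad\text{for a.e. }\delta\in(\delta_*,\delta_0).
\end{equation}
Integrating $(\delta^{-3/2}\cE)'\ge-C\delta^{-1/2}$ then proves \eqref{mono}. We may assume that $\delta\cE'\le\frac32\cE$.

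Let $r=R-\delta$, and define $\tilde v(s,\theta)=v(\min(s,r),\theta)$. Outside $B_r$ we have $J\tilde v=0$. By (b) and the monotonicity of $\eta$,
\[
\int_{|x|>r}e(\tilde v)\le\frac{\xi(r)}{r\eta^2(r)}\,\cE'\le\frac35\,\delta\cE'.
\]
We also have
\[
2\Omega\Big|\int_{|x|>r}\xi Jv\Big|\le(C\delta+o(1))\cE+\delta^2 .
\]
For $\delta\le\Lambda^{-2}$, this is the pointwise bound of Step 2. Otherwise we apply \eqref{wjac} with a cutoff $\zeta$ which increases from $0$ at radius $r-\delta$ to $1$ at radius $r$, and with $z=v(\max(s,r),\theta)$ on its support. On the added annulus, $z$ has zero Jacobian and energy at most $C\delta\cE'$.

It remains to restore the mass. Write $\int\eta^2|\tilde v|^2=(1-m)^{-1}$. The region $|x|>R+\delta$ makes an exponentially small contribution, so the Cauchy--Schwarz inequality gives $|m|\le C\ep(\delta\cE)^{1/2}+\ep^{10}$. We have
\[
\cF\big(\sqrt{1-m}\,\tilde v\big)=\cF(\tilde v)-mB(\tilde v)+\frac{m^2}{4\ep^2}\int\eta^4|\tilde v|^4,
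\]
where
\[
B(z)=\int\frac{\eta^2}2|\nabla z|^2-2\Omega\xi Jz+\frac{\eta^4}{2\ep^2}(|z|^2-1)|z|^2 .
\]
Equation \eqref{veq} gives $B(v)=\ell/2$. Since $\int_{|x|>r}\eta^4\le C\delta^3$, we get
\[
|B(\tilde v)|\le C\Lambda^3+C\ep^{-1}\delta^{3/2}\cE^{1/2}.
\]
So normalizing $\tilde v$ costs at most $C\delta\cE+\delta^2$. The minimality of $v$ now implies
\[
\cE\le\tfrac35\delta\cE'+(C\delta+o(1))\cE+2\delta^2,
\]
and \eqref{ode} follows.
\end{proof}

By \eqref{mono}, we can choose $R_*\in[R-2\delta_*,R-\delta_*]$ such that $\cE'(R-R_*)\le\delta_*^{1/2}\Lambda$. On the circle $r=R_*$, we then have
\begin{equation}\label{circle}
\|\partial_\theta v\|_{L^2(d\theta)}\le\ep^{-1/6},\qquad\big\||v|^2-1\big\|_{L^2(d\theta)}\le\ep^{1/2}.
\end{equation}
By interpolation, $v(R_*,\theta)=(1+O(\ep^\alpha))e^{i\vartheta(\theta)}$ uniformly, where $\vartheta$ is the phase of $v$.

\begin{lem}\label{L.phase}
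The winding number of $e^{i\vartheta}$ is $n$. For each fixed $k\ge1$,
\begin{equation}\label{phase}
\frac1{2\pi}\int_0^{2\pi}\vartheta'e^{-ik\theta}d\theta=h_k\sum_{j=1}^n\Big(\frac{\bar p_j}R\Big)^k(1+O(|p_j|^2))+O(\ep^\alpha),
\end{equation}
where the numbers $h_k>0$ do not depend on $\ep$, and $h_k\sim\frac12\sqrt{\pi k}$ as $k\to\infty$.
\end{lem}

\begin{proof}
We first extend \eqref{jac} to integrals over $B_{R_*}$, for any Lipschitz function $\zeta$. In the annulus $R-\delta_0<r<R-\ep^{1/2}$, we take $t=C\ep^{3/4}$. By \eqref{mono},
\[
\int e_t(v)\le\int e(v)/\eta^2\le C\int\cE'(\delta)\,\frac{d\delta}\delta=o(\Lambda).
\]
The second estimate in (c) shows that this annulus contributes $O(\ep^\alpha)$, even with a cutoff whose gradient is of order $\ep^{-1/2}$. In the annulus $R-2\ep^{1/2}<r<R_*$, the same computation gives $\int|Jv|\le C\ep^{1/4}\Lambda$. A partition of unity proves the extension. Taking $\zeta=1$ and using \eqref{circle}, we obtain the winding number.

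Let $\zeta=G(r)e^{-ik\theta}$ be the solution of $\operatorname{div}(a^{-1}\nabla\zeta)=0$ in $B_R$ which is regular at the origin and satisfies $G(R)=1$. Explicitly,
\[
G=h_k\Big(\frac rR\Big)^k{}_2F_1\Big(A_+,A_-;k+1;\frac{r^2}{R^2}\Big),\qquad A_\pm=\frac{k-1\pm\sqrt{k^2+1}}2 .
\]
Gauss's summation formula gives
\[
h_k=\frac{\Gamma(k+1-A_+)\,\Gamma(k+1-A_-)}{k!}\sim\Gamma(\tfrac32)\sqrt k .
\]
The function $G$ is Lipschitz on $[0,R]$. The conjugate function $\zeta^*=irG'e^{-ik\theta}/(ka)$ satisfies $a\nabla\zeta^*=\nabla^\perp\zeta$. In $B_{R_*}$, it obeys $|\nabla\zeta^*|\le C/(R-r)$ and $|\zeta^*|\le C\Lambda$. We extend it outside $B_{R_*}$ independently of $r$.

Let $j=(iv,\nabla v)$. Equation \eqref{veq} implies $\operatorname{div}(\eta^2j)=\Omega\eta^2\partial_\theta(|v|^2-1)$. Testing with $\zeta^*$, we get $\int\eta^2j\cdot\nabla\zeta^*=O(\ep\Lambda^3)$. The part of this integral outside $B_{R_*}$ is $O(\ep^\alpha)$ by \eqref{mono}. Inside, replacing $\eta^2$ by $a$ costs at most
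\[
\ep^\alpha\int_{B_{R_*}}\frac{\eta^2|\nabla v|}{R-r}\le C\ep^\alpha\Lambda^2 .
\]
Thus $\int_{B_{R_*}}j\cdot\nabla^\perp\zeta=O(\ep^\alpha)$. By Stokes' theorem,
\[
G(R_*)\int_0^{2\pi}|v|^2\vartheta'e^{-ik\theta}d\theta=2\int_{B_{R_*}}\zeta Jv+O(\ep^\alpha)=2\pi\sum_j\zeta(p_j)+O(\ep^\alpha).
\]
Since $G(R_*)=1+O(\delta_*)$, \eqref{phase} follows from \eqref{circle}.
\end{proof}

\subsection{From the edge of the bulk to infinity}

\begin{lem}\label{L.out}
Let $F$ be the function associated by Theorem \ref{T2} with $u$, after rescaling. There are positive constants $C_\ep$ and $t_\ep$ such that $\tilde F(w)=C_\ep F(t_\ep w)$ satisfies
\[
\tilde F(e^{i\theta})=e^{i\vartheta(\theta)}+O(\ep^\alpha)
\]
uniformly in $\theta$. For $3R\le r\le\exp(\ep^{-1/3})$, a positive multiple of $u(r,\cdot)$ satisfies the same estimate.
\end{lem}

\begin{proof}
\emph{Step 1. Crossing the boundary layer.} Let $R_1=R+\delta_*$. By \eqref{veq},
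\[
r\eta^2v_m'(r)=-\int_r^\infty\eta^2\big[(m^2s^{-2}-2\Omega m-\ell)v_m+\mathcal N_m\big]s\,ds .
\]
For $R_*\le r\le R_1$, (b) and Lemma \ref{L.edge} give $\int_r^\infty\eta^2\sup_\theta|v|\,s\,ds\le C\delta_*\eta^2(r)$. Beyond $R_1$ the term $\mathcal N$ is exponentially small, while \eqref{mono} gives
\[
\int_{R_*}^{R_1}\|\mathcal N\|_{L^2(d\theta)}\,ds\le C\ep^{-1}\delta_*^{5/4}\Lambda .
\]
We take the $\ell^2$ norm over $|m|\le M$ and integrate in $r$. This yields
\begin{equation}\label{cross}
\sum_{|m|\le M}|v_m(R_1)-v_m(R_*)|\le CM^{1/2}\delta_*\big(M^2\delta_*+\ep^{-1}\delta_*^{5/4}\Lambda\big)\le C\ep^{0.045}.
\end{equation}

\emph{Step 2. Reduction to the linear equation.} Elliptic estimates and Harnack's inequality at scale $\ep$ give $|\nabla u|\le C\ep^{-1}\eta$ on $r=R_1$. So $\sum_m|v_m(R_1)|\le C/\ep$. The function $\ep^{-1/2}u(\sqrt\ep\,\cdot)$ solves \eqref{GP} with $W=0$ and $\mu=\lambda/\ep$. The radius $R_1/\sqrt\ep$ is admissible for it, because $q\ge c\delta_*/\ep$ there and $\eta(R_1)$ is exponentially small.

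We express the functions $\Psi_m$ in the present variable $r$, and put
\[
\kappa_m(r)=\frac{\Psi_m(r)}{\Psi_0(r)(r/R_1)^{\om m}} .
\]
Proposition \ref{P.ext} gives, for $r\ge R_1$,
\begin{equation}\label{rep}
\frac{u(r,\theta)}{\eta(R_1)\Psi_0(r)}=\sum_m\big(v_m(R_1)+z_m(r)\big)\kappa_m(r)\Big(\frac r{R_1}\Big)^{\om m}e^{im\theta},\qquad\sum_m\sup|z_m|\le\ep^{10}.
\end{equation}
Letting $r\to\infty$ in each mode, we see that
\[
\tilde F(w):=\sum_m\big(v_m(R_1)+z_m(\infty)\big)\kappa_m(\infty)w^m
\]
has the form $C_\ep F(t_\ep w)$.

\emph{Step 3. The multipliers $\kappa_m$.} In these variables,
\[
rP_m'=P_m^2-m^2+2\Omega mr^2-\ep^{-2}r^2(r^2-\lambda).
\]
The barrier arguments of Lemma \ref{L.psi} give $\ep^{-1}r(r^2-\lambda)^{1/2}\le P_0\le\ep^{-1}r^2$. In particular $0\le\ep^{-1}r^2-P_0\le\lambda/\ep$. The function $Y=-r\kappa_m'/\kappa_m=P_m-P_0+\om m$ tends to zero at infinity, and it solves
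\begin{equation}\label{Y}
rY'=Y^2+2(P_0-\om m)Y-S=(P_m+P_0-\om m)Y-S,
\end{equation}
where
\[
S=(1-\om^2)m^2-2\om m(\ep^{-1}r^2-P_0)=(1-\om^2)m^2+O(\Omega|m|).
\]

If $|m|\ge C\Omega$, then $S\ge m^2/2$. The function $Y$ could not return to zero after becoming nonpositive, so $Y>0$ and $\kappa_m\le1$.

If $|m|\le M$, the coefficient $P_m+P_0-\om m$ is at least $P_0/2$. Integrating \eqref{Y} from infinity, we get
\[
|Y|\le\frac{C\ep\Omega m^2}{r(r^2-\lambda)^{1/2}} .
\]
Hence $|\log\kappa_m|\le C\ep\Omega m^2$. Together with the previous bound, this gives
\begin{equation}\label{klow}
\kappa_m\le2,\qquad|\kappa_m-1|\le C\ep\Omega m^2\qquad(|m|\le M).
\end{equation}

If $|m|>M$, put $Y_*=c\,\ep M|m|$ with $c$ small. On $[2R,4R]$, \eqref{Y} gives $rY'\le-m^2/4$ whenever $0\le Y\le Y_*$. If $Y\le Y_*$ at some point of $[2R,3R]$, then $Y$ would vanish within a distance $C\ep$, which is impossible. Therefore
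\begin{equation}\label{khigh}
\kappa_m(r)\le e^{-c\ep M|m|}\qquad(|m|>M,\ r\ge3R).
\end{equation}

\emph{Step 4. Summation.} Since $\ep M^2=\ep^{-0.02}$, \eqref{khigh} shows that the modes $|m|>M$ of $\tilde F(e^{i\theta})$ are exponentially small. By \eqref{circle},
\[
\sum_{|m|>M}|v_m(R_*)|\le CM^{-1/2}\ep^{-1/6},\qquad\ep\Omega\sum_{|m|\le M}m^2|v_m(R_*)|\le C\ep\Omega M^{3/2}\ep^{-1/6}.
\]
Both bounds are $O(\ep^\alpha)$. With \eqref{cross} and \eqref{klow}, they prove the estimate for $\tilde F$.

If $3R\le r\le\exp(\ep^{-1/3})$, then $\om\log(r/R_1)\le\ep^{0.66}$. For $|m|>M$, the additional factor $(r/R_1)^{\om m}$ in \eqref{rep} is absorbed by \eqref{khigh}. For $|m|\le M$, it equals $1+O(\ep^{0.66}|m|)$, which produces an error $CM^{1/2}\ep^{0.66-1/6}+O(\ep^\alpha)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The statement about the annulus follows from Lemmas \ref{L.phase} and \ref{L.out}. These lemmas also show that $\tilde F$ has winding number $n$ on the unit circle. Thus $d_\infty(u)-n$ is the number of zeros of $\tilde F$ in $\{|w|>1\}$.

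Suppose that this number equals a fixed integer $N$ along a sequence $\ep\to0$, and call the zeros $w_1,\dots,w_N$. Since $\tilde F$ has order less than $2$,
\[
\tilde F(w)=w^ne^{cw+h(1/w)}\prod_{i=1}^N\Big(1-\frac w{w_i}\Big),
\]
with $h$ holomorphic near the closed unit disk. For $k\ge2$, the $k$-th Fourier coefficient of $\log(w^{-n}\tilde F)$ on the unit circle is therefore $-k^{-1}\sum_iw_i^{-k}$. By Lemma \ref{L.out}, it is also $k^{-1}$ times the left-hand side of \eqref{phase}, up to an error $O(\ep^\alpha)$.

Let $\varrho=\max_j|p_j|/R$. Since $n\ge2$, (d) gives $c\,\Omega^{-1/2}\le\varrho\le C\Omega^{-1/2}$. With $z_i=1/(\varrho w_i)$ and $q_j=\bar p_j/(R\varrho)$, we obtain, for every fixed $k\ge2$,
\begin{equation}\label{power}
\sum_{i=1}^Nz_i^k=-h_k\sum_{j=1}^nq_j^k+o(1),\qquad\max_j|q_j|=1 .
\end{equation}

We now use a consequence of Dirichlet's theorem on simultaneous approximation: if a finite family of complex numbers $\zeta_i$ has maximal modulus $1$, then
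\[
\limsup_{k\to\infty}\Big|\sum_i\zeta_i^k\Big|\ge1 .
\]
This shows first that the $z_i$ are bounded. Otherwise we could divide them by their maximal modulus and pass to the limit in \eqref{power}, and we would get such a family whose power sums vanish for all $k\ge2$.

Along a subsequence, we can thus pass to the limit in \eqref{power} for all $k\ge2$. As $k\to\infty$, the limiting right-hand side is unbounded but is $O(\sqrt k)$. The limiting left-hand side is bounded if all $|z_i|\le1$, and otherwise it grows exponentially along a subsequence. This contradiction shows that $d_\infty(u_\ep)\to+\infty$.
\end{proof}

\end{document}
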